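\documentclass{amsart}
\usepackage{amssymb,hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem*{rem*}{Remark}
\newtheorem{que}{Question}
\newcommand{\M}{\mathcal M}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\En}{\mathcal E}
\newcommand{\mm}{\mathfrak m}
\newcommand{\bL}{\mathbf L}
\newcommand{\bX}{\overline X}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\dl}{\langle\!\langle}
\newcommand{\dr}{\rangle\!\rangle}

\begin{document}
\title[The size of the spectral gap]{The size of the spectral gap of random hyperbolic surfaces with many cusps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine, up to logarithmic factors, the first eigenvalue of a Weil--Petersson random surface of genus $g\geq2$ with $n$ cusps whenever $n/\sqrt g\to\infty$. Its order is $\sqrt g/n$ for $n\leq g$, it is $g^{1/4}n^{-3/4}$ for $g\leq n\leq g^3$, and it is $g/n$ for $n\geq g^3$. Up to a logarithmic distance from the transition at $g^3$, we also find the joint limit law of the lowest eigenvalues.
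\end{abstract}
\maketitle

\section{Introduction}
The Laplacian of a cusped hyperbolic surface $X$ of finite area has essential spectrum $[\frac14,\infty)$. Below it lie finitely many eigenvalues $0=\lambda_0<\lambda_1\leq\lambda_2\leq\cdots$, and we put $\lambda_j=\frac14$ once these run out. We study them when $X$ is drawn from the Weil--Petersson probability measure on the moduli space $\M_{g,n}$ of surfaces of genus $g$ with $n$ cusps.

Random closed surfaces of large genus have a uniform spectral gap by Mirzakhani \cite{Mir13}, and the gap tends to $\frac14$ by Anantharaman--Monk \cite{AM}; see also Hide--Macera--Thomas \cite{HMT}. For $n=o(\sqrt g)$, following \cite{Hide,SW,HWX}, the limit $\frac14$ was obtained by Huang \cite{Huang} and by He--Hide--Macera--Thomas--Wu--Zhang \cite{HHMTWZ}.

More cusps destroy the gap. The main theorem of Shen--Wu \cite{SW} states that $\lambda_1\to0$ in probability if $n/\sqrt g\to\infty$ and $n/g\to0$. Their proof gives $\lambda_1\prec(\sqrt g/n)^{1/2}$. For large $n/g$, Zograf \cite{Zo} showed that $\lambda_1\prec g/n$ on every surface, and Hide--Thomas \cite{HT} found linearly many small eigenvalues in fixed genus. Recently Wang, Li, Qiu, Wang, Zhong, Chen and Xia \cite{W+} obtained volume asymptotics that are uniform in $n$, and used them to remove the hypothesis $n/g\to0$. They also prove Poisson laws for the low spectrum when $n\asymp\sqrt g$ and, after rescaling, in certain ranges above this scale. This leaves the following question.

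\begin{que}\label{q1}
How small is $\lambda_1$, for an arbitrary growth of $n$ beyond $\sqrt g$?
\end{que}

Throughout, $(g,n)$ runs through a sequence with
\[
g\geq2\quad\text{and}\quad n/\sqrt g\to\infty .
\]
The genus may stay bounded. An event holds \emph{with high probability} (w.h.p.) if its probability tends to $1$. Set
\[
\Lambda=\min\Big\{\frac{g^{1/4}(g+n)^{1/4}}{n},\ \frac gn\Big\}\asymp
\begin{cases}
g^{1/2}n^{-1},& n\leq g,\\
g^{1/4}n^{-3/4},& g\leq n\leq g^3,\\
g\,n^{-1},& n\geq g^3.
\end{cases}
\]

\begin{theorem}\label{mt1}
For every sequence $\omega\to\infty$, w.h.p.
\[
\Lambda\,(\log n)^{-40}\leq\lambda_1(X)\leq\omega\Lambda .
\]
\end{theorem}

Below the transition at $g^3$ we can be exact. Let $V_{g,n}$ be the volume of $\M_{g,n}$, let $\mu$ be the explicit function of $(n-1)/(2g-1)$ defined in \eqref{mu}, and put
\begin{equation}\label{lstar}
\lambda_*=\Big(2\pi^4n\sum_{k\geq2}(k-1)^2\frac{V_{0,k+1}}{k!}\mu^{k-1}\Big)^{-1/2}.
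\end{equation}
We will see that $\lambda_*\asymp g^{1/4}(g+n)^{1/4}/n$. If $j_0$ is the first zero of the Bessel function $J_0$, then as $g\to\infty$,
\begin{equation}\label{lstar2}
\lambda_*\sim\frac{\sqrt{8g}}{\pi n}\ \text{ if }\frac ng\to0,\qquad
\lambda_*\sim\frac{20^{1/4}}{\pi\sqrt{j_0}}\,\frac{g^{1/4}}{n^{3/4}}\ \text{ if }\frac ng\to\infty .
\end{equation}

\begin{theorem}\label{mt2}
Assume also that $n\leq g^3(\log g)^{-160}$. Then $(\lambda_j(X)/\lambda_*)_{j\geq1}$ converges in finite-dimensional distributions to the ordered points of a Poisson process on $(0,\infty)$ of intensity $2t\,dt$. In particular,
\[
\operatorname{Prob}\big(\lambda_1(X)>t\lambda_*\big)\to e^{-t^2}.
\]
\end{theorem}

\begin{rem*}
\begin{enumerate}
\item The exponent $3$ in Theorem \ref{mt2} is optimal. If $n/g^3\to\infty$, Zograf's bound gives $\lambda_1=o(\lambda_*)$ on every surface.
\item For fixed $g\geq2$, Theorem \ref{mt1} gives $\lambda_1=n^{-1+o(1)}$. So Zograf's bound is nearly attained by typical surfaces.
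\item We claim no novelty for Theorem \ref{mt2} inside the ranges treated in \cite{W+}, nor for the statistics of short geodesics in Subsection \ref{s-neck}. To our knowledge, the lower bound over the whole range, the validity of the limit law up to $g^{3-o(1)}$, and the transition at $g^3$ are new.
\item The volume asymptotics of the preprint \cite{W+} are an input to our proofs (Theorem \ref{t-vol}). None of its spectral results is used. The powers of the logarithm are not optimized.
\end{enumerate}
\end{rem*}

The difficulty lies in the lower bound. A piece with $n/g$ cusps behind a curve of bounded length has isoperimetric ratio about $g/n$, and Cheeger's inequality squares this ratio. We therefore use the conformal invariance of the Dirichlet energy, and study the closed Riemann surface $\bX$ obtained by filling in the cusps. A conformal bottleneck of $\bX$ need not be a short geodesic of $X$. However, by an identity of Wang--Xue \cite{WX} it carries a family of non-simple geodesics of definite total weight. We apply Mirzakhani's first moment method \cite{Mir13} to the subsurfaces that these geodesics span. We cannot compute the weights, but we can bound them by planting the same subsurfaces in auxiliary random surfaces, where McShane's identity limits their total mass.

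Grouping geodesics by the subsurface they fill goes back to \cite{MP,WuXue}. First moment isoperimetry at a positive density of handles appears for triangulations in \cite{BCL}. The passage from collars to eigenvalues is classical; see \cite{Burger}.

\subsection*{Notations}
The letters $c,C$ denote positive absolute constants that may change from line to line. We write $f\prec h$ for $f\leq Ch$, and $f\asymp h$ if also $h\prec f$. We put $m=1+n/g$, $|\bL|=\sum L_i$, $\En(f)=\int|\nabla f|^2$ and $\Var f=\min_{u\in\R}\|f-u\|_{L^2(X)}^2$. The set of cusps is $P\subset\bX$. We always take $n$ large, so that $g\leq n^2$.

\subsection*{Plan of the paper}
Section \ref{sec-pre} collects background, and Section \ref{sec-wp} contains the volume estimates. Section \ref{sec-band} introduces the two objects that we count. Section \ref{sec-conf} studies $\bX$ and proves a Poincar\'e inequality. The theorems are proved in Section \ref{sec-proof}, and Section \ref{sec-que} records what remains open.

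\section{Preliminaries}\label{sec-pre}

\subsection{Volumes and their generating series}
By \cite{Mir07b}, the volume of the moduli space with boundary lengths $\bL$ is
\[
V_{g,n}(\bL)=\int_{\overline\M_{g,n}}\exp\Big(2\pi^2\kappa_1+\tfrac12\sum L_i^2\psi_i\Big),
\]
and the intersection numbers involved are non-negative. By \cite[Lemma 3.2]{Mir13},
\begin{equation}\label{mir}
1\leq \frac{V_{g,n}(\bL)}{V_{g,n}}\leq e^{|\bL|/2},\quad V_{g-1,n+4}\leq V_{g,n+2},\quad V_{g,n+1}\asymp(2g-2+n)V_{g,n}.
\end{equation}
For $\bL\in\R_{\geq0}^b$ put, omitting unstable terms,
\[
F_g(\bL;\nu)=\sum_{k\geq0}\frac{\nu^k}{k!}V_{g,b+k}(\bL,0^k),\qquad F_g^{(b)}(\nu)=F_g(0^b;\nu).
\]
Let $Z(r)=\frac{\sqrt{2r}}{2\pi}J_1(2\pi\sqrt{2r})$, so that $Z'(r)=J_0(2\pi\sqrt{2r})$. Put
\[
R_c=\frac{j_0^2}{8\pi^2},\qquad \mu_c=Z(R_c),\qquad \alpha_c=\sqrt{2R_c}=0.38\ldots
\]
Let $R:[0,\mu_c]\to[0,R_c]$ be the inverse of $Z$, and write $\delta=\delta(\nu)=R_c-R(\nu)$. We use the following facts from \cite{ManZ,IZ,BZ}. First, $F_0^{(2)}=R$ and
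\begin{equation}\label{planar}
\begin{aligned}
F_0(L_1,L_2;\nu)&=\int_0^{R}I_0(L_1\sqrt{2r})I_0(L_2\sqrt{2r})\,dr,\\
F_0(L;\nu)&=\int_0^{R}(\nu-Z(r))I_0(L\sqrt{2r})\,dr .
\end{aligned}
\end{equation}
Both are $\prec e^{\alpha_c|\bL|}$ for $\nu\leq\mu_c$. Second, for fixed $g\geq1$ and $\nu<\mu_c$, the function $F_g(\bL;\nu)$ is a finite linear combination of products $\prod_i\partial_r^{k_i}I_0(L_i\sqrt{2r})|_{r=R}$. So it is $O_{g,b,\nu}(e^{\alpha_c|\bL|})$. Third, for each fixed $g$,
\begin{equation}\label{manz}
V_{g,n}\asymp_g n!\,n^{(5g-7)/2}\mu_c^{-n}\qquad(n\geq1,\ 2g-2+n>0).
\end{equation}

\subsection{Two identities}
\begin{theorem}[Wang--Xue {\cite[Theorem 1.1]{WX}}]\label{t-wx}
Let $S$ be a complete hyperbolic surface, possibly with funnels. Let $S'$ be $S$ minus finitely many points, with its own complete hyperbolic metric. For every primitive oriented closed geodesic $\gamma$ of $S$,
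\[
\frac1{e^{\ell_S(\gamma)}-1}=\sum_{\gamma'}\frac1{e^{\ell_{S'}(\gamma')}-1},
\]
where $\gamma'$ runs over the oriented closed geodesics of $S'$ that are homotopic to $\gamma$ in $S$.
\end{theorem}

\begin{theorem}[McShane \cite{McS}]\label{t-mcs}
On a surface of genus at least $2$ with one cusp,
$\sum(1+e^{(\ell_1+\ell_2)/2})^{-1}=\frac12$.
The sum is over the embedded pairs of pants containing the cusp, and $\ell_1,\ell_2$ are their boundary lengths.
\end{theorem}

\subsection{Collars and cuts}
See \cite[Chapter 4]{Buser} for the following facts. A simple closed geodesic $\gamma$ of length $\ell\leq1$ has a standard collar, conformal to $(\R/\Z)\times(0,M_\gamma)$ with $M_\gamma=\pi/\ell+O(1)$. These collars and the standard cusp regions are pairwise disjoint. In each of them, at flat distance $d$ from the boundary, the hyperbolic density and the injectivity radius are $\asymp1/(1+d)$.

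The \emph{$\epsilon$-thin part} is the set of points lying on a non-contractible loop shorter than $\epsilon$. For small $\epsilon$ it lies in the cusp regions and in the collars of the geodesics shorter than $\epsilon$, at flat distance more than $1$ from their boundaries. By the Schwarz lemma, the core of an essential annulus of modulus $M$ is homotopic to a curve of length at most $\pi/M$.

We also use a standard observation of Yau (see \cite{Mohar} for graphs). In a finite connected graph with positive weights on vertices and edges, the Cheeger constant is attained by a cut both of whose sides are connected.

\section{WP volume}\label{sec-wp}

\subsection{Uniform asymptotics}
We restate \cite[Subsection 1.1 and Theorem 1.1]{W+}. The variables $x,Y$ used there are $2\pi^2\nu$ and $2\pi^2R$.

\begin{theorem}[\cite{W+}]\label{t-vol}
For $0\leq\nu<\mu_c$ there is a unique $T\in(R_c,\frac18]$ with $\int_R^TZ'(r)(T-r)^{-1/2}dr=0$. The function $A(\nu)=\sqrt8\int_R^TZ'(r)\sqrt{T-r}\,dr$ is positive, with $A(0)=1/(4\pi^2)$ and $A'=-\sqrt{8(T-R)}$. The function $\xi=-\nu A'/A$ increases from $0$ to $\infty$. Let $h=2g-1$ and $\xi(\nu)=k/h$. Then as $g\to\infty$, uniformly in $k\geq0$,
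\[
V_{g,k+1}=\big(1+O(1/g)\big)\,\varpi(\nu)\frac{\Gamma(h)}{\sqrt h}A(\nu)^{-h}\Big(\frac k{e\nu}\Big)^k .
\]
Here $\varpi$ is positive and continuous on $[0,\mu_c)$. With $r_s=T-(T-R)s^2$, the function $\varpi^2$ is an absolute constant times
\[
\frac{\xi}{\nu\xi'}\cdot\frac A{(T-R)^{3/2}}\Big(\int_0^1(1-s^2)\frac{Z(r_s)}{r_s}\,ds\Big)^{-1}.
\]
\end{theorem}

The zero of $Z'$ at $R_c$ is simple, and the equation for $T$ reads $\int_0^1Z'(r_s)\,ds=0$. So near $\delta=0$, the function $T-R=\frac32\delta+O(\delta^2)$ is analytic in $\delta$. It follows that on $[0,\mu_c)$,
\begin{equation}\label{edge}
\mu_c-\nu\asymp\delta^2,\quad R'\asymp\delta^{-1},\quad A\asymp\delta^{5/2},\quad 1+\xi\asymp\delta^{-2},\quad \nu\xi'\asymp\xi(1+\xi).
\end{equation}
Moreover $A'^2\sim12\delta$ and $\varpi\sim c\,\xi^{-3/4}$ as $\delta\to0$. The function $A(\nu)^{-h}\nu^{-k}$ is smallest where $\xi(\nu)=k/h$. Using \eqref{manz} for bounded genus, we obtain for all $g\geq1$ and $k\geq0$
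\begin{equation}\label{two}
\frac{V_{g,k+1}}{k!}\asymp\Gamma(h)\,p(h,k)\inf_\nu A(\nu)^{-h}\nu^{-k},\qquad p(h,k)=\frac{(1+k/h)^{-3/4}}{\sqrt{h(k+1)}} .
\end{equation}
Take $\nu_1=\nu+c\delta^2/g$, so that $A(\nu_1)^{-h}\prec A(\nu)^{-h}$. Bounding the infimum by its value at $\nu_1$ and summing over $k$ gives
\begin{equation}\label{Fb}
F_g^{(b)}(\nu)\leq(Cbg/\delta^2)^b\,\Gamma(2g-1)A(\nu)^{1-2g}\qquad(g,b\geq1).
\end{equation}

For our pair $(g,n)$, define $\mu$ and $\Omega$ by
\begin{equation}\label{mu}
\xi(\mu)=\frac{n-1}{2g-1},\qquad \Omega=\frac{\mu^n}{n!}V_{g,n}.
\end{equation}
Then $\mu\asymp n/(g+n)$, $\delta(\mu)\asymp m^{-1/2}$ and $\mu/\mu_c\leq e^{-c/m}$. By \eqref{two},
\begin{equation}\label{Omega}
\Omega\geq n^{-C}\Gamma(2g-1)A(\mu)^{1-2g}.
\end{equation}
By \eqref{manz}, $V_{0,k+1}/k!\asymp k^{-5/2}\mu_c^{-k}$. Hence
\[
\lambda_*^{-2}\asymp n\mu\sqrt m\asymp\frac{n^2}{\sqrt{g(g+n)}},\qquad \Lambda\asymp\min\{\lambda_*,1/m\}.
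\]
As $\mu\to0$, the sum in \eqref{lstar} is $\sim\mu/2$ and $\xi\sim4\pi^2\mu$. As $\mu\to\mu_c$, the sum is $\sim\mu_cR'(\mu)$ and $\xi\sim\frac54\mu_c/(\mu_c-\mu)$. Since $|Z''(R_c)|=16\pi^4\mu_c/j_0^2$, this gives \eqref{lstar2}.

\begin{lemma}\label{l-ratio}
Let $h=2g-1$.
\begin{enumerate}
\item For $0\leq j<n$,
\[
\frac{V_{g,n-j}/(n-j-1)!}{V_{g,n}/(n-1)!}\prec\mu^j\,\frac{p(h,n-j-1)}{p(h,n-1)} .
\]
If $g\to\infty$ and $j^2=o(nm)$, the left side is $\sim\mu^j$.
\item $\sum_{g_1=1}^{g-1}\sum_{k=0}^n\binom nkV_{g_1,k+1}V_{g-g_1,n-k+1}\prec V_{g,n}$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) The inequality is \eqref{two} with $\nu=\mu$. The logarithm of the infimum in \eqref{two} has $k$-derivative $-\log\nu$. Its second derivative is $-1/(h\nu\xi')$, which is $O(1/(nm))$ for $k\asymp n$. Since $j=o(n)$, the two prefactors in Theorem \ref{t-vol} are asymptotically equal. This gives the equivalent.

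(2) Put $h_1=2g_1-1$ and $h_2=h-1-h_1$. By \eqref{two}, a term divided by $V_{g,n}$ is
\[
\prec\frac{nA(\mu)}{\mu}\cdot\frac{\Gamma(h_1)\Gamma(h_2)}{\Gamma(h)}\cdot\frac{p(h_1,k)\,p(h_2,n-k)}{p(h,n-1)} .
\]
The first factor is $\prec g$. The second sums over $g_1$ to $O(g^{-2})$. The third sums over $k$ to $O(\sqrt g)$, because $\sum_kp(h_i,k)\prec1$ and $p(h_i,k)\prec\sqrt g\,p(h,n-1)$ for $k\geq n/2$.
\end{proof}

\subsection{An upper bound for long boundaries}
Fix a large absolute constant $m_0$. Put $\alpha=\frac12$ if $m<m_0$, and $\alpha=\sqrt{2R_c+2\delta(\mu)}$ if $m\geq m_0$. In the second case $\alpha-\alpha_c\asymp m^{-1/2}$.

\begin{lemma}\label{l-up}
For $1\leq g',b\leq g$ and $\bL\in\R^b_{\geq0}$,
\[
F_{g'}(\bL;\mu)\leq n^{Cb}e^{\alpha|\bL|}\,\Gamma(2g'-1)A(\mu)^{1-2g'} .
\]
\end{lemma}
\begin{proof}
For $m<m_0$, use \eqref{mir} and \eqref{Fb}. Let $m\geq m_0$. Freeze all the lengths but one and write $F(L)=F_{g'}(L,\bL';\mu)$. In Mirzakhani's recursion \cite{Mir07}, keep only the pairs of pants that contain a cusp or cut off a punctured disc. This gives
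\begin{equation}\label{rec}
LF(L)\geq\int_0^\infty\mathcal D(L,s)\,\sigma(ds),\qquad \mathcal D(L,s)=2\log\frac{e^{L/2}+e^{s/2}}{e^{-L/2}+e^{s/2}},
\end{equation}
where $\sigma$ is the convolution of $yF(y)\,dy$ with the sum of $xF_0(x;\mu)\,dx$ and an atom of mass $\mu$ at $0$. Dividing by $L$ and letting $L\to0$ gives $\int e^{-s/2}d\sigma\leq F(0)$. Since $\partial_L\mathcal D\geq(1+e^{(s-L)/2})^{-1}$,
\[
\alpha\int_0^\infty e^{-\alpha L}\mathcal D(L,s)\,dL\geq\frac{2\pi}{\sin2\pi\alpha}e^{-\alpha s}-\frac{e^{-s/2}}{1/2-\alpha}.
\]
Put $\widehat F=\int_0^\infty e^{-\alpha L}LF(L)\,dL$, which is finite because $\alpha>\alpha_c$. Then \eqref{rec} yields $\widehat F\geq\Xi\widehat F-CF(0)$, where
\[
\Xi=\frac{2\pi}{\alpha\sin2\pi\alpha}\Big(\mu+\int_0^\infty e^{-\alpha x}xF_0(x;\mu)\,dx\Big)=\frac{2\pi}{\sin2\pi\alpha}\int_0^{R}\frac{Z'(r)\,dr}{\sqrt{\alpha^2-2r}} .
\]
The second equality uses \eqref{planar}, the formula $\int_0^\infty xe^{-\alpha x}I_0(x\sqrt{2r})\,dx=\alpha(\alpha^2-2r)^{-3/2}$, and an integration by parts. If the last integral is extended to $\alpha^2/2=R+2\delta$, it equals $\frac{\sin2\pi\alpha}{2\pi}$. Hence, for $m_0$ large,
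\[
\Xi-1=-\frac{2\pi}{\sin2\pi\alpha}\int_R^{R+2\delta}\frac{Z'(r)\,dr}{\sqrt{\alpha^2-2r}}\asymp\int_0^{2\delta}\frac{(u-\delta)\,du}{\sqrt{2\delta-u}}\asymp\delta^{3/2}.
\]
Thus $\widehat F\prec\delta^{-3/2}F(0)$. As $F$ is increasing, $F(L)\prec\delta^{-3/2}e^{\alpha L}F(0)$. Apply this to each boundary in turn and use \eqref{Fb}.
\end{proof}

\subsection{A lower bound for long boundaries}
In the next lemma it is essential that $\beta>\alpha_c$.

\begin{lemma}\label{l-low}
Let $\delta=\delta(\nu)$ be small and $\beta=\sqrt{2R_c+\delta/2}$. If $g'\geq1000$ and $L_1+L_2\leq g'/1000$, then
\[
F_{g'-1}(L_1,L_2,0,0;\nu)\geq(g'/\delta)^{-C}e^{\beta(L_1+L_2)}F^{(3)}_{g'}(\nu).
\]
\end{lemma}
\begin{proof}
Let $0\leq i\leq g'/50$, $h'=2(g'-1-i)-1$ and $k=\lfloor h'\xi(\nu)\rfloor$. The infimum in \eqref{two} for $(h',k)$ is comparable to its value at $\nu$. Also
\[
(k-2i-3)/\nu\geq0.96\cdot2g'\,|A'|/A .
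\]
Keep only the term of $F^{(2i+4)}_{g'-1-i}$ that contains $V_{g'-1-i,k+1}$. Using \eqref{Fb} and $(0.96A')^2\geq10\delta$, we get
\begin{equation}\label{handles}
\begin{aligned}
F^{(2i+4)}_{g'-1-i}(\nu)&\geq(g'/\delta)^{-C}(0.96A')^{2i}\,\Gamma(2g'-1)A^{1-2g'}\\
&\geq(g'/\delta)^{-C}(10\delta)^iF_{g'}^{(3)}(\nu).
\end{aligned}
\end{equation}

Let $\dl\tau_{d_1}\cdots\tau_{d_b}\dr_g=\sum_k\frac{\nu^k}{k!}\int_{\overline\M_{g,b+k}}e^{2\pi^2\kappa_1}\prod\psi_i^{d_i}$. Inserting $e^{2\pi^2\kappa_1}$ only translates the variables of the Witten--Kontsevich potential \cite{ManZ}. So the KdV equations \cite{Wit,Kon} hold:
\[
(2d+1)\dl\tau_d\tau_0^2\dr=\dl\tau_{d-1}\tau_0\dr\dl\tau_0^3\dr+2\dl\tau_{d-1}\tau_0^2\dr\dl\tau_0^2\dr+\tfrac14\dl\tau_{d-1}\tau_0^4\dr .
\]
Here the last term has genus one less, and further insertions are distributed by the Leibniz rule. All terms are non-negative, and $\dl\tau_0^2\dr_0=R$. Put
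\[
G_g^b(d_1,d_2)=(2d_1+1)!!\,(2d_2+1)!!\,\dl\tau_{d_1}\tau_{d_2}\tau_0^b\dr_g .
\]
For $b\geq2$ and $d_1\geq1$ we obtain
\[
G_g^b(d_1,d_2)\geq2R\,G_g^b(d_1-1,d_2)+\tfrac14G_{g-1}^{b+2}(d_1-1,d_2),
\]
and likewise in $d_2$. For $d=d_1+d_2\leq g'/50$, iteration and \eqref{handles} give
\[
G^2_{g'-1}(d_1,d_2)\geq\sum_{i=0}^d\binom di(2R)^{d-i}4^{-i}F^{(2i+4)}_{g'-1-i}\geq(g'/\delta)^{-C}\beta^{2d}F^{(3)}_{g'},
\]
since $2R+\frac52\delta=\beta^2$. Finally,
\[
F_{g'-1}(L_1,L_2,0,0;\nu)=\sum_{d_1,d_2}G^2_{g'-1}(d_1,d_2)\prod_{i=1}^2\frac{L_i^{2d_i}}{(2d_i+1)!},
\]
and the terms with $d_i\leq g'/100$ carry at least half of the series of $\sinh(\beta L_i)/(\beta L_i)$.
\end{proof}

\section{Necks and bands}\label{sec-band}

\subsection{Necks}\label{s-neck}
A \emph{neck} is a simple closed geodesic $\gamma$ of length at most $1$ that bounds a disc $D_\gamma$ in $\bX$. The discs of two necks are nested or disjoint. If $D_\gamma$ contains $k_\gamma$ cusps, put
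\[
\theta_\gamma=\frac{\ell(\gamma)}{2\pi^2(k_\gamma-1)} .
\]
Order the necks so that $\theta_1\leq\theta_2\leq\cdots$.

\begin{proposition}\label{p-neck}
\begin{enumerate}
\item If $\epsilon\to0$, then w.h.p.\ every simple closed geodesic shorter than $\epsilon$ is a neck. W.h.p.\ every neck has $k_\gamma\leq n/2$, and there is no nested chain of $\lceil\log n\rceil$ necks shorter than $1/\log n$.
\item The expected number of necks with $k_\gamma\leq n/2$ and $\theta_\gamma\leq t\lambda_*$ is $\prec t^2$. The expected number of nested pairs of such necks is $\prec t^4(m\lambda_*)^2$.
\item If $m\lambda_*\to0$, then $(\theta_j/\lambda_*)_j$ converges to the Poisson process of intensity $2t\,dt$. For fixed $j$, w.h.p.\ the first $j$ necks have disjoint discs, length $o(1)$ and $k_\gamma=o(n)$.
\end{enumerate}
\end{proposition}
\begin{proof}
We use Mirzakhani's integration formula \cite[Theorem 7.1]{Mir07} and \eqref{mir}. By Lemma \ref{l-ratio}(2) and $V_{g-1,n+2}\leq V_{g,n}$, the expected number of simple closed geodesics shorter than $\epsilon$ that are not necks is $\prec\epsilon^2$.

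The expected number of necks with $k$ cusps and length at most $\ell$ is
\begin{equation}\label{neckcount}
\frac{n!\,V_{g,n-k+1}}{(n-k)!\,V_{g,n}}\cdot\frac{V_{0,k+1}}{k!}\cdot\frac{\ell^2}2\,(1+O(\ell)).
\end{equation}
By Lemma \ref{l-ratio}(1), the terms with $k>n/2$ and $\ell=1$ sum to
\[
O\big(n^{-3/2}/p(h,n-1)\big)=O\big(g^{1/2}m^{3/4}/n\big)=o(1).
\]
By \eqref{planar}, \eqref{Fb} and \eqref{Omega}, the expected number of nested chains of $q$ necks shorter than $\epsilon$ is at most $n^C(C\epsilon^2)^q$. This proves (1).

For $k\leq n/2$, the first factor in \eqref{neckcount} is $\prec n\mu^{k-1}$. Taking $\ell=2\pi^2(k-1)t\lambda_*$, truncated at $1$, gives the first bound in (2). It also shows that the necks with $k>Km$ contribute $O(t^2e^{-cK})$. By \eqref{manz}, nested pairs contribute
\[
\prec n(t\lambda_*)^4\sum_{k\geq3}(\mu/\mu_c)^{k-1}k^2\sum_{k'<k}k'^{-1/2}(k-k')^{-3/2}\prec n(t\lambda_*)^4\mu\,m^{5/2}\prec t^4(m\lambda_*)^2 .
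\]

In (3) we have $g\to\infty$. Put $K=\min\{g,n,1/(m\lambda_*)\}^{1/10}$. Let $I$ be a finite union of bounded intervals. Call a neck \emph{counted} if $k_\gamma\leq Km$ and $\theta_\gamma/\lambda_*\in I$. Such necks have length $o(1)$. By the equivalent in Lemma \ref{l-ratio}(1), the expected number of ordered $q$-tuples of counted necks with disjoint discs is
\[
(1+o(1))\Big(2\pi^4n\lambda_*^2\sum_{2\leq k\leq Km}(k-1)^2\frac{V_{0,k+1}}{k!}\mu^{k-1}\int_I2t\,dt\Big)^q\longrightarrow\Big(\int_I2t\,dt\Big)^q .
\]
The tuples in which some disc contains a further counted neck contribute $O((m\lambda_*)^2)$, by the computation for nested pairs. So the number of innermost counted necks has the factorial moments of a Poisson variable in the limit. By (1), (2) and the bound for $k>Km$, w.h.p.\ these are all the necks with $\theta_\gamma/\lambda_*\in I$. This proves (3).
\end{proof}

\subsection{Bands}
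A \emph{band} $Y$ is a hyperbolic surface of genus $0$ with two ordered geodesic boundaries $\partial_1,\partial_2$ and $j(Y)\geq1$ cusps. We also regard a co-oriented simple closed geodesic as a band with $j=0$ and two equal boundary lengths. A \emph{sub-band} of $Y$ is a band in $Y$ whose boundaries are parallel to those of $Y$ once the cusps are filled in.

A \emph{ring} is an embedded annulus $U\subset\bX$ with ordered ends. We shrink rings slightly, without comment, so that their closures are smooth and disjoint and their boundaries avoid $P$. A family of disjoint rings is \emph{admissible} if every component of its complement in $X$ has negative Euler characteristic. Then each $U\setminus P$ straightens to a band $\widehat U\subset X$, and these bands are disjoint.

A \emph{weight} is a measurable function $v\geq0$ of the isometry class of a band. For $j\geq1$, let $\mm_j[v]$ be the measure on pairs $(L_1,L_2)$ with density
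\[
\frac{L_1L_2}{j!}\int_{\M_{0,j+2}(L_1,L_2,0^j)}v(Y)\,dY .
\]
Let $\mm_0[v]$ be the measure $v(L)L\,dL$ on the diagonal.

Fix a topological pattern of $s$ disjoint bands in a surface of genus $g'$, leaving the distribution of the cusps free. Let $S$ run over the complementary components. The integration formula holds for functions of the moduli of the pieces, with the same proof \cite[Section 7]{Mir07}. All boundaries are labelled, so no symmetry factor appears:
\begin{equation}\label{int}
\sum_{n'}\frac{\nu^{n'}}{n'!}\int_{\M_{g',n'}}\sum_{(Y_i)}\prod_iv_i(Y_i)
=\sum_{(j_i)}\int\prod_SF_{g(S)}(\bL_S;\nu)\prod_i\nu^{j_i}d\mm_{j_i}[v_i].
\end{equation}
Additional distinguished cusps may be placed in the components $S$. Keeping only the term $n'=n$, we see that the expectation of $\sum\prod v_i(Y_i)$ on $\M_{g,n}$ is at most $\Omega^{-1}$ times the right side at $\nu=\mu$. If a disc or a cylinder $S$ is required to contain at least $a$ cusps, then by \eqref{planar} its factor may be replaced by
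\begin{equation}\label{gain}
(\mu/\mu_c)^aF_0(\bL_S;\mu_c)\prec e^{-ca/m}e^{\alpha|\bL_S|}.
\end{equation}

\subsection{The figure-eight weight}
Let $z$ be a cusp of a band $Y$. Filling in the other cusps gives a topological pair of pants $Y_z$. Its \emph{figure eight} is the primitive class $\partial_1\partial_2^{-1}$, where $\partial_1,\partial_2$ carry the boundary orientation. Define
\[
w(Y,z)=\sum_\gamma\frac1{e^{\ell(\gamma)}-1},\qquad w(Y)=\sum_zw(Y,z),\qquad\mm_j=\mm_j[w].
\]
Here $\gamma$ runs over the oriented closed geodesics of $Y$ that represent the figure eight in $Y_z$ and lie in no smaller sub-band containing $z$.

\begin{lemma}\label{l-w}
\begin{enumerate}
\item Let $U\cong(\R/N\Z)\times(0,1)$, $N\geq1$, belong to an admissible family. Let $z$ be a cusp at height in $[\frac13,\frac23]$. Then the sum of $w(Y,z)$ over the sub-bands $Y\ni z$ of $\widehat U$ is at least $e^{-CN}$.
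\item In any surface of genus at least $2$ with a cusp $z$, the sum of $w(Y,z)$ over the non-separating bands $Y\ni z$ is at most $C$.
\item In any punctured sphere with cusps $x,y,z$, the sum of $w(Y,z)$ over the bands $Y\ni z$ with $x$ beyond $\partial_1$ and $y$ beyond $\partial_2$ is at most $C$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Join the circles at heights $\frac16$ and $\frac56$ by a vertical segment opposite to $z$. This shows that the figure eight has length $\prec N$ in the complete metric of $U\setminus\{z\}$. Apply Theorem \ref{t-wx} to $U\setminus\{z\}$ and $U\setminus P$. Distinct closed geodesics of $U\setminus P$ give distinct geodesics of $\widehat U$, and these are shorter by the Schwarz lemma. Each of them lies in a minimal sub-band $Y\ni z$, and is then counted in $w(Y,z)$.

(2), (3) Let $S$ be obtained by filling in all the cusps except $z$, respectively except $x,y,z$. A band $Y$ as in the statement determines a pair of pants $\Pi$ in $S$ with ordered boundary. In case (3), $\Pi=S$.

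We claim that $\Pi$ and a geodesic $\gamma$ counted in $w(Y,z)$ determine $Y$. The curve $\gamma$ separates $\partial_1$, $\partial_2$ and $z$ pairwise, for otherwise it would be a power of a boundary curve of $Y_z$. The component of $Y\setminus\gamma$ adjacent to $\partial_i$ contains no cusp, for otherwise straightening its other boundary would give a smaller sub-band containing $\gamma$ and $z$. So $\partial_i$ is homotopic to a boundary curve of a regular neighbourhood of $\gamma$. Apart from these two, every boundary curve of the neighbourhood is trivial in $S$ or encircles $z$. This identifies $\partial_1$ and $\partial_2$, and proves the claim.

By Theorem \ref{t-wx}, the bands with a given $\Pi$ therefore contribute at most $(e^\ell-1)^{-1}$, where $\ell$ is the length in $S$ of the figure eight of $\Pi$. If $\ell_1,\ell_2\geq0$ are the boundary lengths of $\Pi$, then $\cosh\frac\ell2=1+2\cosh\frac{\ell_1}2\cosh\frac{\ell_2}2$ by \cite[Section 4.2]{Buser}. So the contribution is $\prec e^{-\ell_1-\ell_2}$. This proves (3), and (2) follows from Theorem \ref{t-mcs}.
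\end{proof}

The next estimate says that a band with $j$ cusps typically has perimeter at most about $\sqrt j$.

\begin{proposition}\label{p-gauss}
There is $t_0\in(0,\frac12)$ such that for all $0<t\leq t_0$ and $j\geq1$,
\[
\mu_c^j\int e^{(\alpha_c+t)(L_1+L_2)}d\mm_j\leq t^{-C}e^{Ct^2j}.
\]
\end{proposition}
\begin{proof}
Choose $\nu$ so that $\beta=\alpha_c+2t$ in Lemma \ref{l-low}. Then $\delta\asymp t$ and $\mu_c/\nu\leq e^{Ct^2}$. Apply \eqref{int} to one non-separating band in genus $g'$, with two distinguished cusps outside it. By Lemma \ref{l-w}(2),
\[
\nu^j\int F_{g'-1}(L_1,L_2,0,0;\nu)\,d\mm_j\leq C\sum_{n'}\frac{\nu^{n'}}{n'!}\,n'V_{g',n'+2}=C\nu F_{g'}^{(3)}(\nu).
\]
Take $g'=1000u$ with $u\geq1$ an integer. Lemma \ref{l-low} gives
\[
\nu^j\int_{L_1+L_2\leq u}e^{(\alpha_c+2t)(L_1+L_2)}d\mm_j\leq(u/t)^C .
\]
Multiply by $e^{-t(u-1)}$ and sum over $u$.
\end{proof}

\begin{lemma}\label{l-ring}
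For $N\geq1$ and $a\geq0$ there is a weight $v=v_{N,a}$ with the following two properties. If a ring $U$ in an admissible family has modulus at least $1/N$ and contains at most $a$ cusps, then the sum of $v$ over the sub-bands of $\widehat U$ is at least $1$. Moreover,
\[
\sum_j\mu^j\int e^{\alpha(L_1+L_2)}d\mm_j[v]\leq n^Ce^{C(N+a/m)} .
\]
\end{lemma}
\begin{proof}
We may assume that $U\cong(\R/N\Z)\times(0,1)$.

Let $m\geq m_0$. Put $v=e^{CN}w$ on the bands with $1\leq j\leq a$, put $v=1$ on the geodesics of length at most $3\pi N$, and put $v=0$ elsewhere. If the middle third of $U$ contains a cusp, use Lemma \ref{l-w}(1). If not, its core is homotopic to a geodesic of length at most $3\pi N$. The integral bound is Proposition \ref{p-gauss} with $t=\alpha-\alpha_c\asymp m^{-1/2}$.

Let $m<m_0$. In the middle third of $U$, the Schwarz lemma bounds the hyperbolic density of $X$ by $C/\min\{1,\operatorname{dist}(\cdot,P)\}$. Its integral there is $\prec N+a$, so some horizontal circle has length at most $C(N+a)$. Let $v$ be the indicator of the geodesics of at most this length.
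\end{proof}

\begin{lemma}\label{l-theta}
We have
\[
\Theta:=\sum_{j=1}^n\frac{\mu_c^j}j\int I_0(\alpha_cL_1)F_0(L_2,0;\mu_c)\,d\mm_j\prec\log^3n .
\]
\end{lemma}
\begin{proof}
By Proposition \ref{p-gauss} with $t=t_0/\sqrt j$, the region $L_1+L_2>C\sqrt j\log n$ contributes $O(1)$ if $C$ is large. Consider the remaining region for $a\leq j<2a$. Choose $\nu$ with $\delta=1/(C\sqrt{2a}\log n)$. Then $(\mu_c/\nu)^j\prec1$ and $\delta L_i\leq1$. So $I_0(L_i\sqrt{2r})\asymp I_0(\alpha_cL_i)$ for $R_c-2\delta\leq r\leq R_c$, and \eqref{planar} gives
\[
I_0(\alpha_cL_1)\prec\delta^{-1}F_0(L_1,0;\nu),\qquad F_0(L_2,0;\mu_c)\prec F_0(L_2,0;\nu).
\]
By \eqref{int} and Lemma \ref{l-w}(3),
\[
\sum_j\nu^j\int F_0(L_1,0;\nu)F_0(L_2,0;\nu)\,d\mm_j\prec\nu R'(\nu)\prec\delta^{-1}.
\]
Hence the block $a\leq j<2a$ contributes $O(1/(a\delta^2))=O(\log^2n)$. There are $O(\log n)$ dyadic blocks.
\end{proof}

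\section{The compactified surface}\label{sec-conf}
Give $\bX$ its own hyperbolic metric, with area measure $d\bar A$. Balls in this section refer to that metric. Put $\varrho(x)=\min\{1,\operatorname{inj}_{\bX}(x)\}/100$.

\subsection{Cusps in balls and in cylinders}
\begin{proposition}\label{p-ball}
There is $C_1$ such that w.h.p.\ every ball $B(x,\varrho(x))$ contains at most $C_1m\log n$ cusps.
\end{proposition}
\begin{proof}
Let $a\geq2$ be the largest number of cusps in such a ball, attained at $x$. The ball $B(x,2\varrho(x))$ is covered by boundedly many such balls, so it contains at most $Ca$ cusps. Divide $B(x,2\varrho(x))\setminus B(x,\varrho(x))$ into $N$ concentric rings of modulus at least $1/(CN)$. One of them contains at most $Ca/N$ cusps.

By Lemma \ref{l-ring}, the sum of $v_{CN,Ca/N}$ over the bands that surround a disc with at least $a$ cusps is then at least $1$. By \eqref{int}, \eqref{gain}, \eqref{Omega} and Lemmas \ref{l-up} and \ref{l-ring}, this sum has expectation at most
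\[
n^C\exp\Big(CN+\frac{Ca}{Nm}-\frac{ca}m\Big).
\]
Fix $N$ to be a large constant and sum over $C_1m\log n<a\leq n$.
\end{proof}

A \emph{cylinder} is a conformal embedding of $(\R/\Z)\times I$ into $\bX$, where $I$ is an interval. Its \emph{slabs} are the sets $\{i/3\leq t<(i+1)/3\}$, $i\in\Z$, that it contains. A slab is \emph{occupied} if it contains a cusp.

\begin{proposition}\label{p-cyl}
Fix $C_2$ and put $a=C_2m\log n$. W.h.p.\ every cylinder whose slabs each contain at most $a$ cusps has at most $\log^6n$ occupied slabs.
\end{proposition}
\begin{proof}
Constants may depend on $C_2$. A \emph{chain} is a sequence of disjoint bands in which consecutive ones are joined by a component of genus $0$ with two boundaries. Let $L,L'$ be the two outermost lengths of a chain. By \eqref{planar}, \eqref{Omega} and Lemma \ref{l-up}, the outside of the chain contributes to \eqref{int} the factor
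\begin{equation}\label{out}
F_{g-1}(L,L';\mu)+\sum_{g_1=0}^gF_{g_1}(L;\mu)F_{g-g_1}(L';\mu)\leq n^C\Omega\,e^{\alpha(L+L')}.
\end{equation}
Suppose that some cylinder violates the statement.

\underline{Case I: $m<m_0$.} Choose two rings, of three slabs each, with at least $\frac12\log^6n$ cusps between them and at least two cusps beyond each. They form an admissible family. Give both the weight $v_{1,3a}$. By \eqref{gain}, \eqref{out} and Lemma \ref{l-ring}, this situation has probability at most $n^Ce^{-c\log^6n}$.

\underline{Case II: $m\geq m_0$.} Call an occupied slab \emph{balanced} if it has two neighbours, each with at most twice as many cusps as it has. Start at any occupied slab, and keep moving to a neighbour with more than twice as many cusps. Within $\log_2n$ steps we reach a balanced slab or an end of the cylinder. So there are at least $c\log^5n$ balanced slabs.

A balanced slab and its two neighbours form a ring of modulus $1$. We can select $q'\geq c\log^5n$ disjoint rings of this kind, with a cusp between any two and with two cusps beyond each end. Every subfamily is admissible. In each ring, at least a fifth of the cusps lie in the middle slab. So by Lemma \ref{l-w}(1), the sum of $w(Y)/j(Y)$ over its sub-bands with $j\geq1$ is at least $c$.

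Put $q=\lceil\log n\rceil$. Let $\Sigma$ be the sum of $\prod_iw(Y_i)/j(Y_i)$ over all chains of $q$ bands with $1\leq j(Y_i)\leq\min\{3a,n\}$. We have shown that
\[
\Sigma\geq\binom{q'}qc^q\geq(c\log^4n)^q .
\]
We now bound its expectation by \eqref{int}. By \eqref{planar}, the factor joining two consecutive bands satisfies
\[
F_0(L,L';\mu)\leq F_0(L,0;\mu_c)\,I_0(\alpha_cL').
\]
The integral then factorizes. Each of the $q-2$ inner bands contributes at most $\Theta$. By \eqref{out} and Proposition \ref{p-gauss}, the two end bands together with the outside contribute at most $n^Ce^{Ca/m}\Omega\leq n^C\Omega$. Lemma \ref{l-theta} gives $\mathbb E[\Sigma]\leq n^C(C\log^3n)^q$. By Markov's inequality, the probability in question is at most $n^C(C/\log n)^q=o(1)$.
\end{proof}

\subsection{The spectral gap of $\bX$}
\begin{proposition}\label{p-gap}
W.h.p.\ the systole of $\bX$ is at least $c\log^{-7}n$, and $\lambda_1(\bX)\geq c\log^{-18}n$.
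\end{proposition}
\begin{proof}
Let $\bar\ell\leq1$ be the length of a simple closed geodesic of $\bX$. Each slab of its collar is covered by boundedly many balls $B(x,\varrho(x))$. By Propositions \ref{p-ball} and \ref{p-cyl}, the collar contains a sub-annulus without cusps of modulus at least $c/(\bar\ell\log^6n)-1$. Its core is not contractible in $\bX$. By Proposition \ref{p-neck}(1), the corresponding geodesic of $X$ has length at least $1/\log n$. So this modulus is at most $\pi\log n$, which proves the first claim.

Put $r_0=\log^{-8}n$. Take a Delaunay triangulation of $\bX$ whose vertices form a maximal $r_0$-separated set. Its edges have length in $[r_0,2r_0]$ and its angles are bounded below. By Proposition \ref{p-ball}, each triangle contains at most $Cm\log n$ cusps.

Let $\iota=N/|W|$ be the Cheeger constant of its graph. Here $W$ contains at most half of the vertices, $N$ is the number of edges leaving $W$, and both $W$ and its complement are connected. Extend the indicator of $W$ barycentrically to a function $\phi$. The set $\{0<\phi<1\}$ is a union of $s\leq N$ disjoint rings $U_i$. The ring $U_i$ crosses $N_i$ triangles, and $\sum N_i=N$. The energy of $\phi$ on $U_i$ is $\prec N_i$, so $U_i$ has modulus at least $c/N_i$. The numbers $a_i$ of cusps in the rings satisfy $\sum a_i\prec Nm\log n$.

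The rings divide $\bX$ into two connected parts, of genera $g_1\leq g_2$, with $g_1+g_2+s-1=g$. Apply Gauss--Bonnet to the two sides of the polygons joining the midpoints of the cut edges. This gives $g_1\geq cr_0^2|W|-CN$. Hence, for any constant $C_3$, there is $C_4$ such that
\[
\iota\leq\frac{r_0^2}{C_4\log n}\quad\Longrightarrow\quad g_1\geq C_3N\log n .
\]
In that case the family is admissible. Give $U_i$ the weight $v_{CN_i,a_i}$. By \eqref{int}, \eqref{Omega}, Lemmas \ref{l-up} and \ref{l-ring}, and $A\leq1$, rings with given data $s,N_i,a_i,g_1$ exist with probability at most
\[
n^{Cs}e^{C\sum(N_i+a_i/m)}\,\frac{\Gamma(2g_1-1)\Gamma(2g_2-1)}{\Gamma(2g-1)}\leq n^{CN}4^{-g_1}.
\]
For given $N$ and $g_1$ there are at most $n^{CN}$ choices of data. If $C_3$ is large, the sum over $N\geq1$ and $g_1\geq C_3N\log n$ is $o(1)$. So w.h.p.\ $\iota\geq cr_0^2/\log n$.

Apply the discrete Cheeger inequality to the averages of a function over the balls of radius $3r_0$ about the vertices, and the Poincar\'e inequality in balls of radius $O(r_0)$. This gives $\lambda_1(\bX)\geq c\,\iota^2/r_0^2\geq c\log^{-18}n$.
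\end{proof}

\subsection{A Poincar\'e inequality on $X$}
\begin{proposition}\label{p-poin}
Let $\epsilon=1/\log n$. W.h.p.\ every $f\in H^1(X)$ that is locally constant on the $\epsilon$-thin part of $X$ satisfies
\[
\Var f\leq m(\log n)^{36}\,\En(f).
\]
\end{proposition}
\begin{proof}
The function $f$ has a value $f(p)$ at each cusp. Subtract a constant so that $\int f\,d\bar A=0$. By Proposition \ref{p-gap} and the conformal invariance of $\En$,
\begin{equation}\label{P1}
\int f^2d\bar A\prec(\log n)^{18}\En(f).
\end{equation}

For $p\in P$ let $B_p=B(p,r_0)$, with $r_0=\log^{-8}n$. Identify $B_p\setminus\{p\}$ with $(\R/\Z)\times(0,\infty)$, and let $u(t)$ be the mean of $f$ at height $t$. Suppose that $t$ is at distance at least $C/\epsilon$ from $0$ and from the heights of all cusps. By the Schwarz lemma, the circle at height $t$ is then shorter than $\epsilon$ in $X$. It is not contractible in $X$, so it lies in the thin part. By Propositions \ref{p-ball} and \ref{p-cyl}, the remaining heights form a set of measure $\prec\log^7n$. Since $u'$ vanishes off this set, Cauchy--Schwarz gives
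\[
|f(p)-u(t)|^2\prec(\log n)^7\int_{B_p}|\nabla f|^2\qquad\text{for all }t.
\]
Average over $0<t<1$ and sum over $p$. By Proposition \ref{p-ball}, each point lies in at most $C_1m\log n$ of the balls $B_p$. Hence
\begin{equation}\label{P2}
\sum_pf(p)^2\prec m\log n\Big(r_0^{-2}\int f^2d\bar A+(\log n)^7\En(f)\Big)\prec m(\log n)^{35}\En(f).
\end{equation}

Write the metric of $X$ as $e^{2\varphi}$ times that of $\bX$, and let $dA$ be its area measure. Both metrics have curvature $-1$, and $\varphi$ has flux $2\pi$ into each cusp. So Green's formula gives
\[
\int f^2dA=\int f^2d\bar A+2\pi\sum_pf(p)^2-2\int f\,\langle\nabla f,\nabla\varphi\rangle\,dA .
\]
We claim that $|\nabla\varphi|\prec1/\epsilon$ at every point $x$ outside the thin part. Lift the inclusion $X\subset\bX$ to a holomorphic self-map $\Phi$ of the unit disc, with $0$ lying over $x$ and $\Phi(0)=0$. Then $e^{-\varphi}=|\Phi'(\zeta)|(1-|\zeta|^2)/(1-|\Phi(\zeta)|^2)$. The map $\Phi$ is injective on $\{|\zeta|<c\epsilon\}$. So Bieberbach's inequality gives $|\nabla\varphi(x)|\prec|\Phi''(0)/\Phi'(0)|\prec1/\epsilon$, as claimed.

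Since $\nabla f=0$ on the thin part, the last term in Green's formula is at most $\frac12\int f^2dA+C\epsilon^{-2}\En(f)$ in absolute value. The proposition now follows from \eqref{P1} and \eqref{P2}.
\end{proof}

\section{Proofs of Theorems \ref{mt1} and \ref{mt2}}\label{sec-proof}

\subsection{From necks to eigenvalues}
For a neck $\gamma$, let $\phi_\gamma$ be linear in the height on its collar, equal to $1$ on the rest of $D_\gamma$, and equal to $0$ elsewhere. Then $\En(\phi_\gamma)=1/M_\gamma$. The description of the collar gives $\|\phi_\gamma-1_{D_\gamma}\|_{L^1}\to0$ as $\ell(\gamma)\to0$. The area of $D_\gamma\setminus P$ is $2\pi(k_\gamma-1)$, so
\begin{equation}\label{phi}
M_\gamma\|\phi_\gamma\|^2=(1+o(1))/\theta_\gamma\qquad\text{as }\ell(\gamma)\to0.
\end{equation}
The supports of these functions are nested or disjoint, just as the discs are.

\begin{lemma}\label{l-dec}
Let $\epsilon$ be small, and suppose that every simple closed geodesic shorter than $\epsilon$ is a neck. Suppose that $\Var f\leq Q\En(f)$, with $Q\geq1$, for all $f$ that are locally constant on the $\epsilon$-thin part. Then there are linear forms $c_\gamma$ on $H^1(X)$, indexed by the necks shorter than $\epsilon$, such that
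\[
\sum_\gamma\frac{c_\gamma(f)^2}{M_\gamma}\leq\En(f),\qquad\Var\Big(f-\sum_\gamma c_\gamma(f)\phi_\gamma\Big)\prec Q\,\En(f).
\]
\end{lemma}
\begin{proof}
Let $c_\gamma(f)$ be the mean of $f$ on the inner boundary of the collar minus its mean on the outer boundary. Put $\tilde f=f-\sum c_\gamma\phi_\gamma$. Then $\En(f)=\En(\tilde f)+\sum c_\gamma^2/M_\gamma$, and $\tilde f$ has the same mean $u$ on both boundaries of each of these collars. In a cusp region, let $u$ be the mean of $\tilde f$ on the boundary.

In each of these regions put $f_0=u+\eta\,(\tilde f-u)$, where $\eta$ decreases linearly from $1$ on the boundary to $0$ at flat distance $1$. Put $f_0=\tilde f$ elsewhere. The Poincar\'e inequality on a cylinder of height $1$ gives $\En(f_0)\prec\En(f)$. The function $f_0$ is locally constant on the thin part, so $\Var f_0\prec Q\En(f)$. Finally, $\tilde f-f_0$ vanishes outside the collars and cusp regions, whose Dirichlet spectrum lies in $[\frac14,\infty)$. So $\|\tilde f-f_0\|^2\leq4\En(\tilde f-f_0)\prec\En(f)$.
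\end{proof}

Suppose that $m\lambda_*\to0$, and fix $j$. By Proposition \ref{p-neck}(3), w.h.p.\ the functions $\phi_\gamma$ of the first $j$ necks have disjoint supports, which occupy a fraction $o(1)$ of the area. Apply the min--max principle to the span of these functions and the constants. With \eqref{phi}, this gives w.h.p.
\begin{equation}\label{upper}
\lambda_j(X)\leq(1+o(1))\,\theta_j .
\end{equation}

\begin{proof}[Proof of Theorem \ref{mt1}]
For the upper bound we may pass to subsequences. If $m\lambda_*\to0$, use \eqref{upper} and Proposition \ref{p-neck}(3). If $m\lambda_*$ is bounded below, then $n\geq cg^3$ and $\Lambda\asymp g/n$. In that case $n/g\to\infty$, and Zograf's bound $\lambda_1\prec g/n$ \cite[Theorem 2]{Zo} applies.

For the lower bound, take $\epsilon=1/\log n$. By Propositions \ref{p-neck}(1) and \ref{p-poin}, w.h.p.\ Lemma \ref{l-dec} applies with $Q=m(\log n)^{36}$. Moreover, each point lies in the support of at most $\lceil\log n\rceil$ of the functions $\phi_\gamma$ that occur there. So for any set $\mathcal N$ of necks shorter than $\epsilon$, \eqref{phi} gives
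\begin{equation}\label{light}
\Big\|\sum_{\gamma\in\mathcal N}c_\gamma(f)\phi_\gamma\Big\|^2\prec\frac{\log n}{\min_{\mathcal N}\theta_\gamma}\,\En(f).
\end{equation}
By Proposition \ref{p-neck}(1) and (2), w.h.p.\ $\theta_1\geq\lambda_*/\log n$. Hence, for all $f\in H^1(X)$,
\[
\Var f\prec\big(m(\log n)^{36}+\lambda_*^{-1}\log^2n\big)\En(f)\prec\Lambda^{-1}(\log n)^{36}\,\En(f).\qedhere
\]
\end{proof}

\subsection{The limit law when $n\geq g^{3/5}$}
Under the hypothesis of Theorem \ref{mt2} we have $g\to\infty$ and $m\lambda_*\to0$. By \eqref{upper} and Proposition \ref{p-neck}(3), it suffices to prove that for fixed $j$, w.h.p.
\begin{equation}\label{lower}
\lambda_j(X)^{-1/2}\leq(1+o(1))\,\theta_j^{-1/2}+o(\lambda_*^{-1/2}).
\end{equation}
Passing to subsequences, we may treat $n\geq g^{3/5}$ and $n\leq g^{3/5}$ separately.

Let $n\geq g^{3/5}$. Then $m\lambda_*\prec(\log n)^{-40}$. Keep $\epsilon$ and $Q$ as in the proof of Theorem \ref{mt1}, so that $Q=o(1/\lambda_*)$. Call a neck \emph{heavy} if $\theta_\gamma\leq\lambda_*\log^2n$. By Proposition \ref{p-neck}(1) and (2), w.h.p.\ no two heavy necks are nested.

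Let $f$ have mean zero, and let $c_\gamma(f)=0$ for those of the first $j-1$ necks that are shorter than $\epsilon$. These are at most $j$ linear conditions. By \eqref{phi} and disjointness of supports, the heavy part of $\sum c_\gamma\phi_\gamma$ has squared norm at most $(1+o(1))\theta_j^{-1}\En(f)$. By \eqref{light}, the rest has squared norm $o(\lambda_*^{-1})\En(f)$. Lemma \ref{l-dec} and the min--max principle now give \eqref{lower}.

\subsection{The limit law when $n\leq g^{3/5}$}
Here $1/\lambda_*$ may grow more slowly than $\log n$, so we replace Proposition \ref{p-poin} by the Cheeger argument of \cite{Mir13,SW}. Put $\chi=2g-2+n$.

\begin{lemma}\label{l-cheeger}
Let $n\leq g^{3/5}$. W.h.p.\ the following holds. If a simple multi-geodesic divides $X$ into two connected parts, the smaller of area $2\pi k$, then it has length at least $k/10$ or it is a neck with two cusps.
\end{lemma}
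\begin{proof}
For given $k\leq\chi/2$, the smaller part has $O(k^2)$ topological types and contains $i\leq k+1$ cusps. Let $V_1,V_2$ be the volumes of the two moduli spaces with all boundary lengths zero. If there are $s$ curves, the integral over their lengths is at most $e^{k/10}(k/10)^{2s}/(2s)!\leq e^{k/5}$. So each type contributes at most $\binom nie^{k/5}V_1V_2/V_{g,n}$ to the expected number of exceptions.

By \eqref{mir} and \cite[Theorem 1.2]{MZ}, a moduli space of surfaces of area $2\pi k'$ has volume $\prec k'!\,(4\pi^2)^{k'}$, while $V_{g,n}\geq e^{-o(g)}\chi!\,(4\pi^2)^\chi$. Also \eqref{mir} gives $V_2\leq(C/g)^kV_{g,n}$.

For $k=1$, the types other than the two-cusp neck have $i\leq1$ and contribute $O(n/g)$. For $2\leq k\leq cg$, the contribution is at most $n(C(n+k)/g)^k$. If $c$ is small, these terms sum to $O(n^3/g^2)=o(1)$. For $k>cg$, the contribution is at most $e^{o(g)}e^{k/5}\binom\chi k^{-1}\leq e^{o(g)}(e^{1/5}/2)^k$, and these terms also sum to $o(1)$.
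\end{proof}

Take $\epsilon=\lambda_*^{1/4}$. By Lemma \ref{l-cheeger} and Proposition \ref{p-neck}(1), w.h.p.\ all simple closed geodesics shorter than $\epsilon$ are necks with two cusps. In particular none of them are nested.

Consider a system of disjoint curves of total length $\ell$ that avoids the $\epsilon$-thin part and divides $X$ into two connected parts. If one part is a disc, a once-punctured disc or an annulus, then its area is at most $\ell$. Otherwise the system straightens to a multi-geodesic as in Lemma \ref{l-cheeger}, and straightening changes the areas by at most $\ell$. Then $\ell\geq k/10$, or else $k=1$ and $\ell\geq\epsilon$. In every case $\ell$ is at least $c\epsilon$ times the smaller area. By Yau's observation, the same holds for the boundary of any domain, provided that this boundary avoids the thin part.

If $f$ is locally constant on the thin part, almost all of its level sets avoid that part. So the proof of Cheeger's inequality gives $\Var f\prec\epsilon^{-2}\En(f)$. Thus Lemma \ref{l-dec} applies with $Q=C\epsilon^{-2}=o(1/\lambda_*)$. All the functions $\phi_\gamma$ that occur have disjoint supports, and \eqref{lower} follows as before. This completes the proof of Theorem \ref{mt2}. \qed

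\section{One open question on the last regime}\label{sec-que}
Theorem \ref{mt1} answers Question \ref{q1} at the level of exponents for all $g\geq2$. For $n>g^3(\log g)^{-160}$ it leaves a logarithmic factor undetermined, and we do not obtain a limit law there. We have also not treated $g=0,1$, where $\bX$ is not hyperbolic.

\begin{que}
When $n/g^3\to\infty$, what is the exact order of $n\lambda_1(X)/g$? For fixed $g$, does $n\lambda_1(X)$ converge in distribution?
\end{que}

\begin{thebibliography}{99}
\bibitem{AM} N. Anantharaman and L. Monk, \emph{Friedman--Ramanujan functions in random hyperbolic geometry and application to spectral gaps} I, II, arXiv:2304.02678, arXiv:2502.12268.
\bibitem{BZ} T. Budd and B. Zonneveld, \emph{Topological recursion of the Weil--Petersson volumes of hyperbolic surfaces with tight boundaries}, arXiv:2307.04708.
\bibitem{BCL} T. Budzinski, G. Chapuy and B. Louf, \emph{Distances and isoperimetric inequalities in random triangulations of high genus}, arXiv:2311.04005.
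\bibitem{Burger} M. Burger, \emph{Small eigenvalues of Riemann surfaces and graphs}, Math. Z. 205 (1990).
\bibitem{Buser} P. Buser, \emph{Geometry and spectra of compact Riemann surfaces}, Birkh\"auser, 1992.
\bibitem{HHMTWZ} Y. He, W. Hide, D. Macera, J. Thomas, Y. Wu and H. Zhang, \emph{Nearly optimal spectral gaps for random hyperbolic surfaces with not many cusps}, arXiv:2612.03584.
\bibitem{HWX} Y. He, Y. Wu and Y. Xue, \emph{Uniform spectral gaps for random hyperbolic surfaces with not many cusps}, arXiv:2602.08352.
\bibitem{Hide} W. Hide, \emph{Spectral gap for Weil--Petersson random surfaces with cusps}, arXiv:2107.14555.
\bibitem{HMT} W. Hide, D. Macera and J. Thomas, \emph{Spectral gap with polynomial rate for Weil--Petersson random surfaces}, arXiv:2508.14874.
\bibitem{HT} W. Hide and J. Thomas, \emph{Large-$n$ asymptotics for Weil--Petersson volumes of moduli spaces of bordered hyperbolic surfaces}, arXiv:2312.11412.
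\bibitem{Huang} G. Huang, \emph{Spectral gaps near one quarter for Weil--Petersson random surfaces with growing cusp number}, arXiv:2611.01477.
\bibitem{IZ} C. Itzykson and J.-B. Zuber, \emph{Combinatorics of the modular group II: the Kontsevich integrals}, Internat. J. Modern Phys. A 7 (1992).
\bibitem{Kon} M. Kontsevich, \emph{Intersection theory on the moduli space of curves and the matrix Airy function}, Comm. Math. Phys. 147 (1992).
\bibitem{ManZ} Yu. Manin and P. Zograf, \emph{Invertible cohomological field theories and Weil--Petersson volumes}, Ann. Inst. Fourier 50 (2000).
\bibitem{McS} G. McShane, \emph{Simple geodesics and a series constant over Teichm\"uller space}, Invent. Math. 132 (1998).
\bibitem{Mir07} M. Mirzakhani, \emph{Simple geodesics and Weil--Petersson volumes of moduli spaces of bordered Riemann surfaces}, Invent. Math. 167 (2007).
\bibitem{Mir07b} M. Mirzakhani, \emph{Weil--Petersson volumes and intersection theory on the moduli space of curves}, J. Amer. Math. Soc. 20 (2007).
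\bibitem{Mir13} M. Mirzakhani, \emph{Growth of Weil--Petersson volumes and random hyperbolic surfaces of large genus}, J. Differential Geom. 94 (2013).
\bibitem{MP} M. Mirzakhani and B. Petri, \emph{Lengths of closed geodesics on random surfaces of large genus}, Comment. Math. Helv. 94 (2019).
\bibitem{MZ} M. Mirzakhani and P. Zograf, \emph{Towards large genus asymptotics of intersection numbers on moduli spaces of curves}, Geom. Funct. Anal. 25 (2015).
\bibitem{Mohar} B. Mohar, \emph{Isoperimetric numbers of graphs}, J. Combin. Theory Ser. B 47 (1989).
\bibitem{SW} Y. Shen and Y. Wu, \emph{Arbitrarily small spectral gaps for random hyperbolic surfaces with many cusps}, arXiv:2203.15681.
\bibitem{W+} Q. Wang, Z. Li, B. Qiu, S. Wang, Y. Zhong, K. Chen and R. Xia, \emph{Uniform large-genus asymptotics of Weil--Petersson volumes}, arXiv:2610.35492.
\bibitem{WX} Y. Wang and Y. Xue, \emph{The Brownian loop measure on Riemann surfaces and applications to length spectra}, Comm. Pure Appl. Math. 78 (2025); arXiv:2406.09108.
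\bibitem{Wit} E. Witten, \emph{Two-dimensional gravity and intersection theory on moduli space}, Surveys in Differential Geometry 1 (1991).
\bibitem{WuXue} Y. Wu and Y. Xue, \emph{Random hyperbolic surfaces of large genus have first eigenvalues greater than $\frac3{16}-\epsilon$}, Geom. Funct. Anal. 32 (2022).
\bibitem{Zo} P. Zograf, \emph{Small eigenvalues of automorphic Laplacians in spaces of parabolic forms}, Zap. Nauchn. Sem. LOMI 134 (1984); J. Soviet Math. 36 (1987).
\end{thebibliography}
\end{document}
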